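\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Scattering for the intercritical wave equation in two dimensions]{Scattering at critical regularity for the nonradial intercritical wave equation in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove scattering for the defocusing wave equation on $\R^2$ with any odd power $p\geq 7$, for all data in the critical Sobolev space whose low frequencies lie in $\dot H^{1/2}\times\dot H^{-1/2}$. No smallness, symmetry, or spatial weight is assumed.
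\end{abstract}
\maketitle

\section{Introduction}
This paper establishes large data scattering, without symmetry or spatial weights, for
\begin{equation}\label{nlw}
u_{tt}-\Delta u+u^p=0,\qquad (u,u_t)|_{t=0}=f=(u_0,u_1),\qquad u:\R\times\R^2\to\R,
\end{equation}
where $p=2k+1$ and $k\geq3$ is an integer. These are all the odd powers above the conformal power $p=5$. In dimensions three and higher, no odd power lies strictly between the conformal and the energy-critical powers.

Write $\HH^\sigma=\dot H^\sigma\times\dot H^{\sigma-1}$. The rescaling
\begin{equation}\label{scaling}
u(t,x)\mapsto\lambda^{1/k}u(\lambda t,\lambda x)
\end{equation}
preserves both \eqref{nlw} and the $\HH^{s_c}$ norm of the data, where $s_c=1-\frac1k\in(\frac12,1)$. Below this regularity \eqref{nlw} is ill-posed, see \cite{CCT}. The regularity in the following theorem is therefore optimal.

\begin{theorem}\label{main}
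For every $f\in\HH^{s_c}\cap\HH^{1/2}$, the solution to \eqref{nlw} is global, satisfies
\begin{equation}
\|u\|_{L^{3k}(\R\times\R^2)}+\|u\|_{L^6(\R\times\R^2)}<\infty,
\end{equation}
and scatters in $\HH^{s_c}$ and in $\HH^{1/2}$. If also $f\in\HH^1$, then $u$ scatters in $\HH^1$.
\end{theorem}

\begin{corollary}\label{generic}
Scattering in $\HH^{s_c}$ holds for an open and dense set of data in $\HH^{s_c}$.
\end{corollary}

\begin{definition}[Solutions and scattering]
Let $S(t)f$ be the free wave with data $f$. A solution on an interval $I$ is a function $u$ which obeys Duhamel's formula, with $(u,u_t)\in C(I;\HH^{s_c})$, and with $u\in L^{3k}_{t,x}$ and $|\nabla|^{s_c-1/2}u\in L^6_{t,x}$ on compact subintervals. A global solution scatters in $\HH^\sigma$ if there are $f^\pm\in\HH^\sigma$ with
\[
\lim_{t\to\pm\infty}\|(u(t)-S(t)f^\pm,\ u_t(t)-\partial_tS(t)f^\pm)\|_{\HH^\sigma}=0.
\]
\end{definition}

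\begin{remark}
The condition $f\in\HH^{1/2}$ is translation invariant and restricts only the low frequencies. For example, Theorem \ref{main} applies to $(u_0,0)$ for every $u_0\in H^{s_c}(\R^2)$. We do not prove scattering for all of $\HH^{s_c}$. For such data we obtain only the weaker spacetime bound of Theorem \ref{bound}.
\end{remark}

\subsection{Outline of previous results}
Large data scattering for energy-subcritical wave equations goes back to Strauss \cite{Str}, who used the conformal energy. For \eqref{nlw} it was proved by Glassey and Pecher \cite{GP} for smooth, localized data, and by Ginibre and Velo \cite{GV} for data of finite conformal energy. Wei and Yang \cite{WY} reached smaller powers, and Li, Shen, and Wei \cite{LSW} weakened the weight. All of these results require finite energy together with decay at spatial infinity. Wei and Yang \cite[Remark 1.4]{WY} point to the global theory in the critical Sobolev space as an open problem.

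The local theory in that space is due to Lindblad and Sogge \cite{LS}. We state it together with its standard consequences, which follow from Strichartz estimates and the product rule $\||\nabla|^{\sigma-1/2}u^p\|_{L^{6/5}}\lesssim\|u\|_{L^{3k}}^{2k}\||\nabla|^{\sigma-1/2}u\|_{L^6}$.

\begin{theorem}\label{local}
Each $f\in\HH^{s_c}$ has a unique maximal solution, on an interval $(T_-,T_+)$, and finite propagation speed holds. If $u\in L^{3k}([0,T_+)\times\R^2)$, then $T_+=\infty$ and $u$ scatters forward in $\HH^{s_c}$. The set of data for which $u\in L^{3k}(\R\times\R^2)$ is open and contains $0$.

Suppose also that $f\in\HH^\sigma$, $\frac12\leq\sigma\leq1$. Then on every interval $I\ni0$ with $u\in L^{3k}(I\times\R^2)$ we have $(u,u_t)\in C(I;\HH^\sigma)$ and $|\nabla|^{\sigma-1/2}u\in L^6(I\times\R^2)$. If $I=\R$, then $u$ scatters in $\HH^\sigma$.
\end{theorem}

Global results below the energy space began with the Fourier truncation method \cite{Bou,KPV} and the I-method \cite{CKSTT}. Dodson reached the critical regularity for radial data, first in three dimensions \cite{D1,D2} and then in dimensions $d\geq4$ \cite{D}. For nonradial data in three dimensions, \cite{DLMM} proves scattering under the assumption that the critical norm stays bounded. For Schr\"odinger equations with odd powers, Su and Zhao \cite{SZ} and Wang \cite{W} recently treated nonradial data at every regularity strictly above the critical one. Their proofs use conservation of mass, which \eqref{nlw} does not have.

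\subsection{Outline of the argument}
We start from the idea of \cite{D}. There the solution is divided into a part with finite conformal energy and a small rough part. The cross terms are placed in weighted $L^2_{t,x}$ spaces which the conformal energy itself controls, so that the resulting inequality is linear in the energy. The weights are powers of $|x|$, and this is where radial symmetry enters.

Our weight is the potential $u^{p-1}$. In section two we show that it is an admissible weight when its flux through light cones is bounded. Energy flux was used to control the interaction with a random radial free wave in \cite{DLM,Bri}. Weighted $L^2$ estimates for waves with other classes of weights appear in \cite{RV}.

In section three we bound the flux for all time, assuming a spacetime bound with an arbitrarily large exponent. We use a recursion in frequency which absorbs any polynomial loss. This is related to Dodson's long time Strichartz estimates and to the recursion in \cite{SZ}. It requires $u^p$ to be a polynomial.

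In section four we bound the number of unit cubes that carry potential energy $\lambda$ by a power of $1/\lambda$. Counting such concentrations is the strategy of Tao \cite{Tao}, where the count is exponential. We use a Morawetz multiplier built by optimal transport, an idea taken from Serre's compensated integrability \cite{Ser}. Serre's theorem does not apply directly, because the stress-energy tensor of a wave is not positive \cite[Section 4.1]{Ser2}.

In section five these estimates close a bootstrap and give a global spacetime bound. In section six we apply section three a second time, after a conformal inversion, and prove Theorem \ref{main}. After the inversion, the energy in section three is the conformal energy. For the use of conformal maps in scattering theory see \cite{BSZ}.

\medskip
We write $z=(t,x)\in\R^3$, $\partial=(\partial_t,\nabla)$, and $\Box=\partial_t^2-\Delta$. The operator $\Box^{-1}$ is convolution with $\frac1{2\pi}1_{t>|x|}(t^2-|x|^2)^{-1/2}$. Unlabelled integrals, convolutions, and the norms $\|\cdot\|_r$ are taken in spacetime. The spatial Littlewood--Paley projection $P_{\leq N}$ has a radial symbol equal to $1$ for $|\xi|\leq N$ and $0$ for $|\xi|\geq2N$, and $P_N,P_{>N}$ have the usual meaning. The operator $Q_h$ is the analogous projection to spacetime frequencies $\leq1/h$. Both $N$ and $h$ are dyadic. Fix an even $0\leq\varphi\in C_0^\infty(B(0,1))$ on $\R^3$ with integral $1$ and $\varphi>0$ on $|z|\leq\frac12$.

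\section{Strichartz estimates and weighted estimates}
If $U=S(t)f+\Box^{-1}F$, the estimate of Strichartz \cite{Stz} reads
\begin{equation}\label{str}
\|U\|_6+\|(U,U_t)\|_{L^\infty_t\HH^{1/2}}\lesssim\|f\|_{\HH^{1/2}}+\|F\|_{6/5}.
\end{equation}
We also use the Christ--Kiselev lemma \cite{CK}. It states that an operator $F\mapsto\int K(t,t')F(t')dt'$ which is bounded from $L^r_t$ to $L^{\tilde r}_t$, with values in Banach spaces and $r<\tilde r$, stays bounded when the integral is restricted to $t'<t$.

The letter $H$ always denotes a $1$-Lipschitz function on $\R^2$. For $g\geq0$ on $\R^3$ define
\[
\Phi(g)=\sup_{H,\ r>0}\frac1r\int_{H(x)-r<t<H(x)}g,\qquad
[g]_h=\inf\{h\Phi(g_1)+\|g_2\|_1: g\leq g_1+g_2,\ g_i\geq0\}.
\]
The quantity $[g]_h$ is subadditive and translation invariant, and
\begin{equation}\label{basic}
\int_{H-h<t<H}g\leq[g]_h\leq\|g\|_1,\qquad [g]_{h'}\leq\frac{h'}h[g]_h\quad\text{for }h'\geq h.
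\end{equation}
For $V\geq0$ put $\|V\|_{(h)}=[V^{3/2}]_h^{2/3}$, and let
\[
\|U\|_{X_h}=\|U\|_{L^\infty_tL^4_x}+\sup_{\|V\|_{(h)}\leq1}\|V^{1/2}U\|_2,\qquad
\|F\|_{Y_h}=\inf\sum_i\|V_i\|_{(h)}^{1/2}\|F_i\|_2.
\]
The infimum is over finite families with $|F|\leq\sum V_i^{1/2}|F_i|$. By \eqref{basic},
\begin{equation}\label{XY}
\|U\|_6\leq\|U\|_{X_h},\qquad \|F\|_{Y_h}\leq\|F\|_{6/5},\qquad \|U\|_{X_h}\leq(h'/h)^{1/3}\|U\|_{X_{h'}}\quad\text{for }h'\geq h.
\end{equation}
Convolution with a finite measure is bounded for $[\cdot]_h$, for $X_h$, and, by Jensen's inequality, for $\|\cdot\|_{(h)}$.

\begin{lemma}\label{weighted}
Suppose $\Phi(V^{3/2})\leq1$. Let $P,P'$ be multipliers with symbols $\theta(|\xi|/N)$, $\theta'(|\xi|/N)$, for two fixed real functions $\theta,\theta'\in C_0^\infty(0,\infty)$. Then
\begin{gather*}
\|V^{1/2}e^{\pm it|\nabla|}Pf\|_2\lesssim N^{1/6}\|f\|_{L^2(\R^2)},\\
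\Big\|V^{1/2}\int_{t'<t}e^{\pm i(t-t')|\nabla|}PP'(V^{1/2}F)(t')dt'\Big\|_2\lesssim N^{1/3}\|F\|_2.
\end{gather*}
\end{lemma}
\begin{proof}
Rescale to $N=1$. Let $\mathcal AF=\int e^{\mp it|\nabla|}P(V^{1/2}F)dt$, and define $\mathcal A'$ using $P'$. Take a Whitney decomposition of $\{t\neq t'\}$ into squares $I\times I'$ with $|I|=|I'|=T$ dyadic and $|t-t'|\sim T$, and set
\[
\mathcal Q_T(F,F')=\sum_{|I|=|I'|=T}|\langle\mathcal A(1_IF),\mathcal A'(1_{I'}F')\rangle|.
\]
By duality, both claims follow from $\sum_T\mathcal Q_T(F,F')\lesssim\|F\|_2\|F'\|_2$.

Let $E_j=\{2^j\leq V<2^{j+1}\}$, so that $\Phi(1_{E_j})\leq2^{-3j/2}$. Suppose first that $F,F'$ have norm one and are supported in $E_j,E_{j'}$. Put $\alpha=2^jT$ and $\alpha'=2^{j'}T$. By stationary phase, the kernel of $e^{\pm it|\nabla|}PP'$ is $O(|t|^{-1/2}(1+||t|-|x||)^{-2})$. Forward and backward light cones are $1$-Lipschitz graphs, so Schur's test gives
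\begin{equation}\label{schur}
\mathcal Q_T\lesssim T^{-1/2}\,2^{(j+j')/2}\,2^{-3(j+j')/4}=(\alpha\alpha')^{-1/4}.
\end{equation}
Cauchy--Schwarz in time gives $\|\mathcal A(1_IF)\|_{L^2}\lesssim\alpha^{1/2}\|1_IF\|_2$. Taking $F'=F$ and $P'=P$, we find $\|\mathcal AF\|_{L^2}^2\lesssim\sum_T\min(\alpha,\alpha^{-1/2})\lesssim1$. This bound applies to any function supported in one $E_j$, in particular to $1_IF$. Hence $\mathcal Q_T\lesssim\min(1,\alpha)^{1/2}\min(1,\alpha')^{1/2}$. The geometric mean of this and \eqref{schur} is
\[
\mathcal Q_T\lesssim\min(\alpha,1/\alpha)^{1/8}\min(\alpha',1/\alpha')^{1/8}.
\]
For general $F,F'$, decompose along the sets $E_j$ and sum in $j,j',T$ by Young's inequality, as in \cite{KT}.
\end{proof}

Let $D_\zeta F(z)=F(z+\zeta)-F(z)$.

\begin{lemma}\label{linear}
Let $U=S(t)f+\Box^{-1}F$ with $F\in L^{6/5}$. For $N\geq\frac14$, any $h$, and any even $n\geq2$,
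\begin{align}
\|P_{>N}U\|_{X_1}&\lesssim\|P_{>N}f\|_{\HH^{1/2}}+\|F\|_{Y_1},\label{lin1}\\
\|(1-Q_h)U\|_{X_h}&\lesssim_n\|P_{>1/(4h)}f\|_{\HH^{1/2}}+\sup_{|\zeta|\leq h}\|D_\zeta^nF\|_{Y_h}.\label{lin2}
\end{align}
\end{lemma}
\begin{proof}
A weight with $\|V\|_{(1)}\leq1$ obeys $V\leq V_1+V_2$, where $\Phi(V_1^{3/2})+\|V_2\|_{3/2}\lesssim1$. So it suffices to take sources in $L^{6/5}$ or $V_1^{1/2}L^2$, and to measure the output in $L^6\cap L^\infty_t\dot H^{1/2}$ or in $L^2$ with a weight of the same type as $V_1$. When no such weight occurs, use \eqref{str}. Otherwise decompose into frequencies $N'\geq N$. If one weight occurs, Lemma \ref{weighted}, \eqref{str}, and the Christ--Kiselev lemma give a factor $(N')^{-1/3}$. If two occur, Lemma \ref{weighted} for their sum gives $(N')^{-2/3}$. Summing proves \eqref{lin1}.

For \eqref{lin2}, rescale by $U\mapsto h^{1/2}U(hz)$ to $h=1$. The free part is covered by \eqref{lin1}, since $(1-Q_1)S(t)P_{\leq1/4}f=0$. For $\Xi=(\tau,\xi)$ let
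\[
\mathfrak m(\Xi)=\int(2\sin(\zeta\cdot\Xi/2))^n\varphi(\zeta)d\zeta.
\]
Up to sign, this is the symbol of an average of translates of $D^n_\zeta$. It is positive for $\Xi\neq0$, and it is the sum of a positive constant and a Schwartz function. Thus $1-Q_1$ has symbol $\hat\nu\mathfrak m$, where $\nu$ is a finite measure and $\hat\nu=0$ on $|\Xi|\leq1$. It remains to show that $\|\nu*\Box^{-1}F\|_{X_1}\lesssim\|F\|_{Y_1}$.

For $P_{>1/4}\nu*\Box^{-1}F$ this is \eqref{lin1}. The symbol of $P_{\leq1/4}\nu*\Box^{-1}$ is supported away from the light cone, and it and all its derivatives are integrable. Its kernel $K$ is therefore $O((1+|z|)^{-10})$. On a unit cube $\mathsf q$ we have $\int_{\mathsf q}V\lesssim\|V\|_{(1)}$, so
\[
\|K*F\|_{X_1}^2\lesssim\sum_{\mathsf q}\sup_{\mathsf q}|K*F|^2\lesssim\sum_{\mathsf q}\Big(\int_{\mathsf q}|F|\Big)^2\lesssim\|F\|_{Y_1}^2.\qedhere
\]
\end{proof}

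We say that a measure \emph{has order $l$} if it annihilates all polynomials of degree less than $l$.

\begin{lemma}\label{moments}
Suppose $Q_{h'}U\to0$ uniformly as $h'\to\infty$. If $\nu$ has order $l$, total variation $O(1)$, and support in $|z|\lesssim h$, then
\[
\|\nu*U\|_{X_h}\lesssim_l\sum_{h'\geq h}(h/h')^{l-1}\|(1-Q_{h'})U\|_{X_{h'}}.
\]
\end{lemma}
\begin{proof}
Write $U=(1-Q_h)U+\sum_{h'>h}Q_{h'/4}(Q_{h'/2}-Q_{h'})U$. By Taylor's theorem, the kernel of $\nu*Q_{h'/4}$ has $L^1$ norm $O((h/h')^l)$. Now use \eqref{XY}.
\end{proof}

\section{A long time flux estimate}
Let $\D=\{0<t<H_0(x)\}$, and let $a$ be the function which vanishes outside $\D$ and is given in $\D$ by one of
\begin{align*}
&\text{(A)}\quad H_0=T,\qquad a=1;\\
&\text{(B)}\quad H_0=T-|x|,\qquad a=a_0((T_*-t)^2-|x|^2)^{k-2},\qquad a_0>0,\quad T\leq T_*.
\end{align*}
Case (B) arises from the conformal inversion. Suppose that
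\begin{equation}\label{Ueq}
U=S(t)f-\Box^{-1}(aU^p)\quad\text{on }\R^3,\qquad aU^p\in L^{6/5},\qquad aU^{p+1}\in L^1,
\end{equation}
where $f\in\HH^\sigma$ for some $\frac12\leq\sigma<1$. Then $U\in L^\infty_t(L^4+L^{2/(1-\sigma)})$, so Lemma \ref{moments} applies. Set
\[
V=aU^{p-1},\qquad g=aU^{p+1},\qquad\omega=a^{1/2}|U|^{k-2},\qquad\|f\|_*=\|\min(1,|\nabla|^{1/2})f\|_{\HH^{1/2}}.
\]
These quantities are related by
\begin{equation}\label{algebra}
V^{3/2}=\omega g,\qquad a|U|^p=V^{1/2}g^{1/2},\qquad(a|U|^p)^{6/5}=\omega^{-3/5}V^{3/2}.
\end{equation}

\begin{theorem}\label{flux}
For each integer $L\geq1$ there is $c_0(k,L)>0$ with the following property. Let $0<c\leq c_0$ and $0<\eps\leq c^4$, and suppose
\begin{gather}
\|f\|_*^2+\int_{t<4}g+\|aU^p\|^2_{L^{6/5}(t<4)}\leq\eps,\label{H1}\\
\int V^{3/2}\min(1,\eps^{1/2}\omega)^L\leq c.\label{H2}
\end{gather}
Then, with constants depending only on $k$ and $L$,
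\begin{equation}\label{conclusion}
[g]_1\lesssim\eps,\qquad\|V\|_{(1)}\lesssim c^{2/3},\qquad Y:=\sup_{h\geq1}h^{-L-3}\|(1-Q_h)U\|_{X_h}\lesssim\eps^{1/2}.
\end{equation}
\end{theorem}

We first construct the finite energy part of $U$. Let $l=L+5$ and $n=p(p+1)l$. Choose a real $\phi\in C_0^\infty(B((1,0),\frac14))$ with $\int\phi=1$ and $\int\zeta^\alpha\phi(\zeta)d\zeta=0$ for $0<|\alpha|\leq n+2k$. Define
\[
W=\phi*U,\qquad\mathcal C_0=W^p-\phi*U^p,\qquad\mathcal C_\alpha=(\zeta^\alpha\phi)*U^p\quad(0<|\alpha|\leq2k).
\]
Let $\mathcal K=\{|x|+\frac12\leq t\leq3\}$ and $\D^+=\D\cap\{t>3\}$. If $z\in\D^+$, then $z-\mathcal K\subset\D$. Since $a$ is a polynomial in $\D$,
\begin{equation}\label{Weq}
\Box W+aW^p=a\,\mathcal C_0-\sum_{0<|\alpha|\leq 2k}\frac{(-1)^{|\alpha|}}{\alpha!}\partial^\alpha a\ \mathcal C_\alpha\qquad\text{in }\D^+.
\end{equation}
Put $a^\sharp(z)=\inf_{\zeta\in\mathcal K}a(z-\zeta)$. In case (B), each of the factors $T_*-t\pm|x|$ increases by at least $\frac12$ when $z$ is replaced by $z-\zeta$. So in both cases
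\begin{equation}\label{asharp}
\partial_ta\leq0,\qquad a\leq a^\sharp,\qquad|\partial^\alpha a|\lesssim\frac{a^\sharp}{1+H_0-t}\quad(\alpha\neq0)\qquad\text{in }\D^+.
\end{equation}

Consider products $\prod_{i=0}^p(\nu_i*U)$, where the measures $\nu_i$ have total variation $O(1)$ and support in $|z|\leq10$. Such a product has \emph{type $j$} if $j$ of the measures have order $l$ and the others are supported in $\mathcal K$. A \emph{form of type $j$} is a superposition of these products with total weight $O(1)$.

\begin{lemma}\label{forms}
Let $Z$ be $W$ or a first derivative of $W$. Each $Z\mathcal C_\alpha$, $|\alpha|\leq2k$, is a form of type $1$. Moreover, $Z\mathcal C_0=\sum_\mu\partial_\mu\Gamma^\mu+\mathcal R$, where the $\Gamma^\mu$ have type $1$ and $\mathcal R$ has type $2$.
\end{lemma}
\begin{proof}
Write $U^p=W^p+pW^{p-1}(U-W)+(U-W)^2\mathcal P(U,W)$, with $\mathcal P$ a homogeneous polynomial. Here $U-W=(\delta_0-\phi)*U$, and $\delta_0-\phi$ has order $n$. The contribution of the last term to $Z\mathcal C_\alpha$ has both type $1$ and type $2$.

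By Taylor's theorem, $W^p-\phi*W^p$ and $(\zeta^\alpha\phi)*W^p$ are superpositions of $\partial^\beta(W^p)(z-\theta\zeta)$, with $|\beta|=n$, $0\leq\theta\leq1$, and $\zeta\in\operatorname{supp}\phi$. In each term of the Leibniz expansion, some factor receives at least $(p+1)l$ derivatives. The first two terms of $U^p$ therefore contribute superpositions of products $B\cdot(\nu*U)$. In these, $\nu$ has order $(p+1)l$, and $B$ is a product of $p$ factors $\partial^\beta W(z-\theta\zeta)$. Such products have type $1$.

If $\nu$ has order $j\geq1$, then $\nu=\sum_\mu\partial_\mu\nu_\mu$, where $\int Fd\nu_\mu=-\int_0^1\int\zeta_\mu F(\theta\zeta)d\nu(\zeta)d\theta$. Each $\nu_\mu$ is a finite measure of order $j-1$, and
\[
B\,(\nu*U)=\sum_\mu\partial_\mu\big(B\,(\nu_\mu*U)\big)-\sum_\mu\partial_\mu B\,(\nu_\mu*U).
\]
Apply this $pl$ times. The terms under a divergence have type $1$. In the remaining terms $B$ has received $pl$ derivatives, so one of its factors has received at least $l$. These terms have type $2$.
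\end{proof}

\begin{proof}[Proof of Theorem \ref{flux}]
Decreasing $T$ preserves the hypotheses and does not change $U$ on the smaller domain. By \eqref{basic}, $[g]_1$ is a continuous function of $T$ which vanishes at $T=0$. So it suffices to find $A=A(k,L)\geq1$ such that $[g]_1\leq2A\eps$ implies $[g]_1\leq A\eps$. Implicit constants in this proof do not depend on $A$, and $c_0$ is small depending on $A$.

\medskip
\emph{Step 1: the rough part.} By \eqref{lin2} and \eqref{Ueq}, $Y<\infty$. Let $d=\min(t,H_0-t)$, and let $b_h=\min(1,h/d)$ in $\D$. For $0<\delta\leq\infty$ put $V_\delta=V1_{\omega\leq\delta}$ and $F_\delta=a|U|^p1_{\omega>\delta}$. We claim that if $|\zeta|\leq h$ and $z_j=z+j\zeta$, then
\begin{equation}\label{pointwise}
|D^n_\zeta(aU^p)(z)|\lesssim\sum_{j=0}^n\big(F_\delta+V_\delta^{1/2}b_hg^{1/2}\big)(z_j)+\sum_{i,j=0}^nV_\delta(z_i)|D^l_\zeta U(z_j)|.
\end{equation}
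If all $d(z_j)<10nh$, then $b_h\sim1$ at those $z_j$ which lie in $\D$, and \eqref{algebra} gives the claim. Otherwise all $z_j$ lie in $\D$. Since $|\partial\log a|\lesssim1/d$, the values $a(z_j)$ are comparable and $|a(z_j)-a(z)|\lesssim(b_ha)(z_j)$. If $\omega(z_i)=\max_j\omega(z_j)$ exceeds $\delta$, then $(a|U|^p)(z_j)\lesssim F_\delta(z_i)$ for every $j$. If it does not, replace each $a(z_j)$ by $a(z)$, at the cost of the first sum. In the discrete Leibniz expansion of $D^n_\zeta(U^p)$, every term has a factor with at least $l$ differences. This proves \eqref{pointwise}.

Summing \eqref{basic} over layers of thickness $h$ gives $\int b_h^2g\lesssim[g]_h\leq2Ah\eps$. We now choose $\delta$.

If $1\leq h\leq c\eps^{-1/2}$, take $\delta=\infty$, so that $F_\delta=0$. Splitting at $\omega=\eps^{-1/2}$ and using \eqref{algebra} and \eqref{H2},
\begin{equation}\label{Vsmall}
[V^{3/2}]_h\leq\eps^{-1/2}[g]_h+c\leq3Ac.
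\end{equation}
If $h>c\eps^{-1/2}$, take $\delta=c/(h\eps)$. Then $[V_\delta^{3/2}]_h\leq\delta[g]_h\leq2Ac$. Also $1/h\leq\eps^{1/2}\delta\leq1$ and $h\geq\eps^{-1/4}$, so
\[
\|F_\delta\|_{6/5}\leq\big(\delta^{-3/5}(\eps^{1/2}\delta)^{-L}\big)^{5/6}\leq h^{L+1}\leq\eps^{1/2}h^{L+3}.
\]
Lemma \ref{moments} gives $\|D^l_\zeta U\|_{X_h}\lesssim Yh^{L+3}$, and \eqref{H1} gives $\|P_{>1/(4h)}f\|_{\HH^{1/2}}\lesssim(h\eps)^{1/2}$. Inserting \eqref{pointwise} in \eqref{lin2}, we obtain
\[
Y\lesssim\eps^{1/2}+(Ac)^{1/3}(A\eps)^{1/2}+(Ac)^{2/3}Y.
\]
Therefore $Y\lesssim\eps^{1/2}$.

\medskip
\emph{Step 2: the cross terms.} By Lemma \ref{moments}, every factor $\nu*U$ of order $l$ in a form has $X_1$ norm $O(\eps^{1/2})$. For measures supported in $\mathcal K$, the arithmetic-geometric mean inequality and Jensen's inequality give
\[
a^\sharp\prod_{i=2}^p|\nu_i*U|\lesssim\sum_i|\nu_i|*V,\qquad a^\sharp\prod_{i=1}^p|\nu_i*U|\lesssim\sum_i(|\nu_i|*g)^{1/2}(|\nu_i|*V)^{1/2}.
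\]
Let $\gamma$ be the sum of $V(U-W)^2$ and the superposition of all the resulting functions $(|\nu_i|*V)|\nu*U|^2$. Let $g_*$ be the superposition of the functions $|\nu_i|*g$. Thus $g_*$ is the convolution of $g$ with a positive measure of mass $O(1)$ on $\mathcal K$. By Cauchy--Schwarz and \eqref{Vsmall}, each form $\Gamma$ of type $1$ and each form $\mathcal R$ of type $2$ in Lemma \ref{forms} obeys
\begin{equation}\label{errors}
a^\sharp|\Gamma|\lesssim(g_*\gamma)^{1/2},\qquad a^\sharp|\mathcal R|\lesssim\gamma,\qquad\|\gamma\|_1\lesssim(Ac)^{2/3}\eps.
\end{equation}
Considering separately $|U|\leq2|W|$ and $|U|\leq2|U-W|$, we also have
\begin{equation}\label{gW}
g\lesssim aW^{p+1}+\gamma,\qquad aW^{p+1}\lesssim|\phi|*g\qquad\text{in }\D^+.
\end{equation}

\medskip
\emph{Step 3: the energy identity.} Let $G=\frac a{p+1}W^{p+1}$ and $e=\frac12|\partial W|^2+G$. By \eqref{str} and \eqref{gW}, $e\in L^1(\D^+)$. For $t<4$, $W$ depends only on $f$ and on $aU^p1_{t<4}$. Hence \eqref{H1} gives $\int_{\D^+\cap\{t<4\}}e\lesssim\eps$.

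By \eqref{asharp}, $\partial_te-\nabla\cdot(W_t\nabla W)\leq W_t(\Box W+aW^p)$ in $\D^+$. Let $\chi(s)=\min(1,\max(s,0))$. For $H\leq H_0$, multiply this inequality by $\psi=\chi(t-3)\chi(H(x)-t)$ and integrate. By \eqref{Weq}, \eqref{asharp}, Lemma \ref{forms}, and \eqref{errors},
\begin{equation}\label{energy}
\begin{aligned}
\int_{H-1<t<H}\chi(t-3)(e+W_t\nabla H\cdot\nabla W)
&\lesssim\eps+\|\gamma\|_1+\int_{\D^+}\Big(|\partial\psi|+\frac1{1+H_0-t}\Big)(g_*\gamma)^{1/2}\\
&\lesssim\eps+\|\gamma\|_1+[g]_1^{1/2}\|\gamma\|_1^{1/2}\lesssim\eps.
\end{aligned}
\end{equation}
Note that $e+W_t\nabla H\cdot\nabla W\geq G$. A general $H$ can be replaced by $\min(H,H_0)$. So \eqref{H1}, \eqref{gW}, and \eqref{energy} give $\int_{H-1<t<H}g\lesssim\eps$ for every $H$. The function $|\phi|*g$ is bounded by a constant times the integral of $g$ over a ball of radius $2$. It follows that
\begin{equation}\label{Gflux}
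\Phi(G1_{\D^+})\lesssim\Phi(|\phi|*g)\lesssim\eps.
\end{equation}
Using \eqref{gW} once more, $[g]_1\leq C\eps$ with $C$ independent of $A$. Take $A=C$.
\end{proof}

\section{Morawetz estimate}
Throughout this section we assume case (A) and the hypotheses of Theorem \ref{flux}. All integrals are restricted to the slab $4<t<T$.

\begin{theorem}\label{count}
Let $q_0=52k+55$. For $0<\lambda\leq1$, the number of unit lattice cubes $\mathsf q\subset\R^3$ with $\int_{\mathsf q}G\geq\lambda$ is $O(\lambda^{-q_0})$.
\end{theorem}

It will be essential that $q_0$ does not depend on $L$. By \eqref{errors}--\eqref{Gflux},
\begin{equation}\label{facts}
\sup_{t_0}\int_{t_0<t<t_0+1}e+\Phi(G)+[g_*]_1+\|\gamma\|_1\lesssim\eps\leq1.
\end{equation}
In particular we may assume $T>7$. Fix $\psi\in C_0^\infty(4,T)$ with $0\leq\psi\leq1$, $\psi=1$ on $[5,T-1]$, and $|\psi'|\lesssim1$.

Let $m=\operatorname{diag}(-1,1,1)$, and write $M:M'=\operatorname{tr}(MM')$ for symmetric matrices. The stress-energy tensor of $W$ is
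\[
\T=v\otimes v+\mathcal Lm,\qquad v=(-W_t,\nabla W),\qquad\mathcal L=\tfrac12(W_t^2-|\nabla W|^2)-G.
\]
It obeys $|\T|\lesssim e$ and $\partial_\mu\T^{\mu\nu}=-\mathcal C_0v^\nu$. By Lemma \ref{forms} and \eqref{errors},
\begin{equation}\label{div}
\partial_\mu(\T^{\mu\nu}+\Gamma^{\mu\nu})=O(\gamma),\qquad|\Gamma|+|W\mathcal C_0|\lesssim(g_*\gamma)^{1/2}.
\end{equation}
Testing against $\psi\,\partial_\nu\Psi$, for a smooth $\Psi$ with bounded first and second derivatives, gives
\begin{equation}\label{mult}
\Big|\int\psi\,\T:\partial^2\Psi\Big|\lesssim\|\partial\Psi\|_\infty+\int|\Gamma||\partial^2\Psi|.
\end{equation}
A direct computation also gives
\begin{equation}\label{lagr}
\mathcal L=kG+\mathcal Z,\qquad\T:m=(k-2)G+\mathcal Z,\qquad\text{where }\ \mathcal Z=\tfrac14\Box(W^2)-\tfrac12W\mathcal C_0.
\end{equation}

Given points $z_j=(t_j,x_j)$, $1\leq j\leq J$, and a large $R$, set
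\[
r_j=(R^2+|z-z_j|^2)^{1/2},\qquad\Lambda=\Big(\sum_jr_j^{-1}\Big)^{-1},\qquad\kappa=\frac1{k+1}.
\]
Then $|\partial\Lambda|\leq1$ and $|\partial^i\Lambda|\lesssim\Lambda^{1-i}$, uniformly in $J$. Call a smooth scalar or matrix function $M$ a \emph{symbol} if $|\partial^iM|\lesssim\Lambda^{-1-i}$ for $i=0,1,2$. The next lemma shows that $\T$ is almost positive when tested against symbols. Its first estimate is a version of Nakanishi's Morawetz estimate \cite{Nak}.

\begin{lemma}\label{positive}
Let $R$ exceed a constant depending on $k$ and $L$. Let $b$ be a scalar symbol, let $M$ be a positive semidefinite symbol, and let $0<\theta<1$. Then
\begin{gather}
\int\frac G{r_j}\lesssim1,\qquad\Big|\int\psi b\mathcal Z\Big|+\int\frac{|\Gamma|}\Lambda\lesssim J^3R^{-\kappa},\label{weak}\\
\int\psi\,\T:M\geq-C(\theta J+\theta^{-2}J^3R^{-\kappa}).\label{pos}
\end{gather}
\end{lemma}
\begin{proof}
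Integrating by parts, $\int\psi b\Box(W^2)=\int\psi W^2\Box b+\int\psi'(W^2b_t-2bWW_t)$. Hence the second expression in \eqref{weak} is $O(J^2\sum_j\mathcal N_j)$, where
\[
\mathcal N_j=\int\Big(\frac{W^2}{r_j^3}+\frac{(g_*\gamma)^{1/2}}{r_j}+|\psi'|\frac{W^2}{r_j^2}+|\psi'|\frac{|WW_t|}{r_j}\Big).
\]
Let $\mathcal M_j=\int G/r_j$, which is finite. By H\"older's inequality,
\[
\int\frac{W^2}{r_j^3}\lesssim\mathcal M_j^\kappa\Big(\int r_j^{-3-2/k}\Big)^{1-\kappa}\lesssim\mathcal M_j^\kappa R^{-2\kappa},\qquad\int|\psi'|\frac{W^2}{r_j^2}\lesssim R^{-2\kappa}.
\]
Also $\int g_*/r_j\lesssim1+\mathcal M_j$, by \eqref{H1} and \eqref{gW}. Thus $\mathcal N_j\lesssim R^{-\kappa}(1+\mathcal M_j)$.

Now apply \eqref{mult} to the convex function $\Psi=r_j$. We have $\T:\partial^2r_j\geq b\mathcal L$, where
\[
b=m:\partial^2r_j=\frac{R^2+2(t-t_j)^2}{r_j^3}.
\]
The preceding estimates, for the single point $z_j$, give $\int\psi bG\lesssim1+\mathcal N_j$. If $|x-x_j|\leq|t-t_j|$, then $b\geq1/r_j$. The remaining region is foliated by the graphs $t=t_j+s|x-x_j|$, $|s|<1$, so it contributes at most $2\Phi(G)$ to $\mathcal M_j$. The region $\psi\neq1$ contributes $O(1)$. Therefore $\mathcal M_j\lesssim1+R^{-\kappa}\mathcal M_j$, which proves \eqref{weak}.

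For \eqref{pos}, let $\sigma=m:M$, so that $\T:M=M(v,v)+\sigma\mathcal L$. We claim that $\T:M\geq0$ wherever $\sigma\leq0$. If $m(v,v)\geq0$, this holds because $\mathcal L\leq0$. If $v$ is timelike, a Lorentz transformation reduces to $v=(v_0,0)$, and then $\T:M=\frac12v_0^2\operatorname{tr}M-\sigma G\geq0$.

Let $\vartheta=\vartheta_0(\Lambda\sigma/\theta)$, where $0\leq\vartheta_0\leq1$ is smooth, equals $0$ on $(-\infty,-1]$, and equals $1$ on $[0,\infty)$. By the claim and \eqref{lagr},
\[
\T:M\geq\vartheta\,\T:M\geq\vartheta\sigma\mathcal L\geq-k\theta G/\Lambda+\vartheta\sigma\mathcal Z.
\]
Since $\theta^2\vartheta\sigma$ is a symbol, \eqref{pos} follows from \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Let $J=\lceil C_1\lambda^{-2}\rceil$, with $C_1$ large, and let $R=J^{26/\kappa}$ and $\theta=J^{-8}$. The errors in \eqref{weak} and \eqref{pos} are then $O(J^{-7})$. Since $JR/\lambda\sim\lambda^{-q_0}$, it suffices to reach a contradiction when the number of cubes is a large multiple of $JR/\lambda$.

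By \eqref{facts}, each unit time interval meets $O(1/\lambda)$ of the cubes. Let $z_j$ denote the center of the bottom face of a cube $\mathsf q_j$. We can select $2J$ cubes whose times $t_j$ are at distance at least $3R$ from each other and from $4$ and $T$. The balls $B(z_j,R)$ are disjoint, so we can keep $J$ cubes for which
\begin{equation}\label{select}
\int_{\mathsf q_j}G\geq\lambda,\qquad\int_{B(z_j,R)}\gamma\lesssim\frac1J\leq\frac{\lambda^2}{C_1}.
\end{equation}
Define $\Lambda$ using these $J$ points. Put $\eta=J^{-2}$ and $\rho_j=\eta\Lambda(z_j)\in[RJ^{-3},R]$. Let $B_j=B(z_j,\rho_j/10)$, and let $0\leq\chi_j\leq1$ be a bump function supported in $B_j$ and equal to $1$ on $B(z_j,\rho_j/20)$.

\medskip
\emph{Step 1: the averaged tensor has two large eigenvalues.} Let
\[
S_j=\frac1{\rho_j}\int\chi_j\T+\frac CJ\,\mathrm{Id}.
\]
The function $J^{-6}\rho_j^{-1}\chi_j$ is a symbol. By Lemma \ref{positive} and \eqref{lagr}, we can fix $C$ so that $S_j\geq0$ and $S_j:m\geq0$.

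Let $\xi=(1,\xi')$ with $|\xi'|=1$, and let $\mathcal J=\T\xi$. Then $\mathcal J^0\geq G$. Also $|(\mathcal J^1,\mathcal J^2)|\leq\mathcal J^0$, which is the dominant energy condition. Contract \eqref{div} with $\xi$ and test it against
\[
\big(\chi(t-t_j)-\chi(t-t')\big)\,\chi(t-t_j+2-|x-x_j|),\qquad t_j+1\leq t'\leq t_j+\rho_j/100,
\]
where again $\chi(s)=\min(1,\max(s,0))$. The flux through the cone has a favorable sign. By \eqref{facts} and \eqref{select}, the errors are $O(J^{-1/2})$, which is at most $\lambda/2$. Hence $\int_{t'<t<t'+1}\chi_j\mathcal J^0\geq\lambda/2$. Summing in $t'$ and minimizing in $\xi'$,
\[
S_j^{00}-|(S_j^{01},S_j^{02})|\gtrsim\lambda.
\]
Let $\mu_1\geq\mu_2\geq\mu_3\geq0$ be the eigenvalues of $S_j$, and let $\nu=(\nu_0,\nu')$ be a unit eigenvector for $\mu_1$. Then $S_j=\mu_1\nu\otimes\nu+O(\mu_2)$. So $S_j:m\geq0$ implies $\mu_1(\nu_0^2-|\nu'|^2)\leq C\mu_2$, and
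\[
\lambda\lesssim\mu_1|\nu_0|(|\nu_0|-|\nu'|)_++\mu_2\lesssim\mu_2.
\]
We conclude that
\begin{equation}\label{rank}
S_j\gtrsim\lambda(\mathrm{Id}-\nu\otimes\nu).
\end{equation}

\medskip
\emph{Step 2: a convex function with a corner at every $z_j$.} Brenier's theorem \cite{Bre} states that, given two compactly supported probability measures on $\R^2$ with the first absolutely continuous, the gradient of some convex function pushes the first to the second. Let $\mathbf e_0,\mathbf e_1,\mathbf e_2$ be the standard basis of $\R^3$, and let $\pi_i$ be the projection to $\mathbf e_i^\perp$. Choose a convex function $\beta_i$ on the unit disc of $\mathbf e_i^\perp$ whose gradient pushes normalized area to $\frac1J\sum_j\delta_{\pi_iz_j}$. Define
\[
\Psi_i(z)=\sup_{y\in\mathbf e_i^\perp,\ |y|<1}\big(y\cdot z-\beta_i(y)\big).
\]
This function is convex, $1$-Lipschitz, and constant in the direction $\mathbf e_i$. Its Hessian is a matrix valued measure. Put
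\[
M_{ij}=\rho_j^{-2}\int_{B_j}\partial^2\Psi_i,\qquad M_j=\sum_{i=0}^2M_{ij}.
\]
Then $M_{ij}\geq0$, $|M_{ij}|\lesssim1$, and $M_{ij}\mathbf e_i=0$.

Every $y$ with $\nabla\beta_i(y)=\pi_iz_j$ is a subgradient of $\Psi_i$ at $z_j$. These $y$ fill an area of at least $\pi/J$, so two of them obey $|y-y'|\geq J^{-1/2}$. After subtracting an affine function, $\Psi_i$ vanishes at $z_j$ and is at least $\frac12|(y-y')\cdot(z-z_j)|$. By convexity, its radial derivative has mean $\gtrsim J^{-1/2}$ on spheres about $z_j$. The divergence theorem then gives $\operatorname{tr}M_{ij}\gtrsim J^{-1/2}$.

With $\nu$ as in \eqref{rank}, choose $i$ so that $|\nu\cdot\mathbf e_i|^2\geq\frac13$. Then $M_{ij}(\nu,\nu)\leq\frac23\operatorname{tr}M_{ij}$, and so
\begin{equation}\label{gain}
S_j:M_j\gtrsim\lambda J^{-1/2}.
\end{equation}

\medskip
\emph{Step 3: the multiplier.} Define
\[
\tilde\Psi(z,\rho)=\sum_i\int\Psi_i(z+\rho y)\varphi(y)dy,\qquad\Psi(z)=\tilde\Psi(z,\eta\Lambda(z)).
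\]
The function $\tilde\Psi$ is jointly convex in $(z,\rho)$. For $\rho>0$ we have $0\leq\tilde\Psi_\rho\lesssim1$, and the derivatives of $\tilde\Psi$ of order $i\geq1$ are $O(\rho^{1-i})$. In particular $|\partial\Psi|\lesssim1$.

Let $w_j=\Lambda/r_j$, so that $\sum w_j=1$, and let $v_j=(z-z_j)/r_j^2$. Differentiating twice,
\[
\partial^2\Lambda=A_+-A_-,\qquad A_+=\sum_jw_j^2\partial^2r_j\geq0,\qquad A_-=\Lambda\sum_{i,j}w_iw_j(v_i-v_j)\otimes(v_i-v_j).
\]
Both $A_\pm$ are symbols. Put $d_{ij}=|z_i-z_j|$. Inversion in $\R^4$, applied to the points $(R,z-z_j)$, shows that $|v_i-v_j|\leq d_{ij}/(r_ir_j)$. Since $\Lambda\leq\min(r_i,r_j)$ and $d_{ij}\leq r_i+r_j$,
\begin{equation}\label{Aminus}
|A_-|\lesssim\sum_{i\neq j}\frac{d_{ij}^2}{(|t-t_i|+d_{ij})^3},\qquad\text{and hence}\qquad\eta\int e|A_-|\lesssim\eta J^2=1.
\end{equation}

By the chain rule, $\partial^2\Psi=M'-\eta\tilde\Psi_\rho A_-$, where $M'$ is the sum of $\eta\tilde\Psi_\rho A_+$ and the Hessian of $\tilde\Psi$ evaluated on the vectors $(\xi,\eta\,\xi\cdot\partial\Lambda)$. Thus $M'\geq0$. On $B_j$ we have $0.9\rho_j\leq\eta\Lambda\leq1.1\rho_j$, so for some $c_1>0$,
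\[
M'\geq\tfrac12\partial_z^2\tilde\Psi-\eta^2\tilde\Psi_{\rho\rho}\,\mathrm{Id}\geq\rho_j^{-1}(c_1M_j-C\eta^2\mathrm{Id})\qquad\text{on }B_j.
\]
Consequently
\[
\partial^2\Psi=M+\sum_j\frac{\chi_j}{\rho_j}(c_1M_j-C\eta^2\mathrm{Id})-\eta\tilde\Psi_\rho A_-,
\]
where $M\geq0$, and both $J^{-6}M$ and $J^{-6}\partial^2\Psi$ are symbols. Insert this in \eqref{mult}. Lemma \ref{positive}, \eqref{facts}, and \eqref{Aminus} give $\sum_jS_j:M_j\lesssim1$. By \eqref{gain}, $\lambda J^{1/2}\lesssim1$, with a constant independent of $C_1$. For large $C_1$ this is a contradiction.
\end{proof}

\section{A global spacetime bound}
Theorem \ref{flux} derives a flux bound from a spacetime bound, and Theorem \ref{count} goes in the opposite direction. We now combine them.

\begin{theorem}\label{bound}
Let $q=(p+1)(q_0+2)$. For every $f\in\HH^{s_c}$, the solution to \eqref{nlw} is global and
\begin{equation}\label{minbound}
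\int_{\R^3}\min(|u|^{3k},|u|^q)<\infty.
\end{equation}
\end{theorem}
\begin{proof}
It suffices to treat $t>0$. Take $L=q$ in Theorem \ref{flux}. Fix a small $c\leq c_0$, and then a much smaller $\eps$.

We have $\dot H^{s_c}\subset L^{2k}$ and $2k<p+1<\frac{6p}5\leq3k$. So for $T<T_+$, the restriction of $u$ to $0<t<T$ extends to a solution $U$ of \eqref{Ueq} in case (A).

Apply \eqref{scaling} with $\lambda\to0$. By dominated convergence, $\|\min(1,|\nabla|^{1-s_c})f\|_{\HH^{s_c}}\to0$, and this quantity controls $\|f\|_*$. On $0<t<4$, the $L^{3k}$ norm of $u$ tends to zero while the $L^{2k}$ norm stays bounded. After rescaling we may therefore assume $T_+>4$, \eqref{H1}, and
\begin{equation}\label{start}
\|P_{>1}f\|^2_{\HH^{s_c}}+\int_{0<t<4}|u|^{3k}\leq\eps.
\end{equation}

Let $\mathcal B(T)=\int_{0<t<T}\min(|u|^{3k},|u|^q)$. We show that $\mathcal B(T)\leq c$ implies $\mathcal B(T)\leq c/2$. Since $k\geq3$, $\mathcal B(T)\leq c$ implies \eqref{H2}, so Theorems \ref{flux} and \ref{count} apply.

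First consider the rough part. Let $y_N=\|P_{>N}U\|_{X_1}$. For $N\geq2$ we have $P_{>N}Q_1=0$, so $y_N\lesssim\eps^{1/2}$ by \eqref{conclusion}. Fix a dyadic $K\geq2p$, and let $U'=P_{\leq N/K}U$. Then $P_{>N}(a(U')^p)=0$, and
\[
a|U^p-(U')^p|\lesssim\big(V+a(U')^{p-1}\big)|P_{>N/K}U|.
\]
By Jensen's inequality, $\|a(U')^{p-1}\|_{(1)}\lesssim\|V\|_{(1)}\lesssim c^{2/3}$. Thus \eqref{lin1} gives
\[
y_N\lesssim\|P_{>N}f\|_{\HH^{1/2}}+c^{2/3}y_{N/K},\qquad N\geq2K.
\]
Square this, multiply by $N^{2s_c-1}$, and sum over a finite range of $N$. For small $c$ the last term is absorbed, and \eqref{start} yields $\sum_{N\geq2}N^{2s_c-1}y_N^2\lesssim\eps$.

The $X_1$ norm controls $L^6$ and $L^\infty_tL^4_x$. Bernstein's inequality and interpolation give $\|P_NU\|_{3k}\lesssim N^{s_c-1/2}\|P_NU\|_{X_1}$. Hence $\|P_{>2}U\|_{3k}\lesssim\eps^{1/2}$, by the Littlewood--Paley inequality. Similarly, Lemma \ref{moments} gives $\|P_{\leq2}(U-W)\|_{3k}\lesssim\|U-W\|_{X_1}\lesssim\eps^{1/2}$. Therefore
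\begin{equation}\label{rough}
\|U-W\|_{3k}\lesssim\eps^{1/2}.
\end{equation}

Next consider $W$, and restrict $G$ to $4<t<T$. Theorem \ref{count} gives $\sum_{\mathsf q}(\int_{\mathsf q}G)^{q_0+1}\lesssim1$, and \eqref{facts} gives $\int_{\mathsf q}G\lesssim\eps$. By \eqref{H1} and \eqref{gW}, $\sum_{\mathsf q}(\int_{\mathsf q}g)^{q_0+2}\lesssim\eps$. Since $W(z)^{p+1}\lesssim\int_{B(z,2)}g$ in $\D^+$,
\begin{equation}\label{smooth}
\int_{4<t<T}|W|^q\lesssim\eps.
\end{equation}

Now $\min(|u|^{3k},|u|^q)\lesssim|U-W|^{3k}+|W|^q$ in $\D$. By \eqref{start}--\eqref{smooth}, $\mathcal B(T)\lesssim\eps$, which is at most $c/2$. By continuity, $\mathcal B(T)\leq c$ for all $T<T_+$.

Finally, $|u|^{3k}\leq\min(|u|^{3k},|u|^q)+u^{p+1}$, and $\int_{0<t<T}u^{p+1}\leq(T+1)[g]_1$. If $T_+$ were finite, $u$ would lie in $L^{3k}([0,T_+)\times\R^2)$, contrary to Theorem \ref{local}.
\end{proof}

\section{Conformal energy and scattering}
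\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{local} and \ref{bound}, $u$ is global and lies in $L^6\cap L^{3k}$ on bounded time intervals. By Theorem \ref{local} and time reversal, it suffices to show that $u\in L^{3k}(t>0)$.

Multiplication by a bump function at scale $R$ is bounded on $\dot H^\sigma(\R^2)$ for $|\sigma|<1$, uniformly in $R$. So for large $R$, $f$ agrees on $|x|>R$ with data which lie in $\HH^{1/2}$ and are small in $\HH^{s_c}$. By finite propagation speed, $u\in L^6\cap L^{3k}$ on $\{t>0,\ |x|>t+R\}$. After a time translation we may assume that this holds on $\{t>0,\ |x|>t-1\}$.

On the cone $t>|x|$ define
\[
\tau=(t^2-|x|^2)^{1/2},\qquad\iota(t,x)=(\tilde t,\tilde x)=\Big(1-\frac t{\tau^2},\frac x{\tau^2}\Big).
\]
This is a diffeomorphism onto the backward cone $|\tilde x|<1-\tilde t$, and it preserves the causal order. Writing $m(z)=|x|^2-t^2$,
\begin{equation}\label{inv}
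m(\iota z-\iota z')=\frac{m(z-z')}{\tau(z)^2\tau(z')^2},\qquad d\tilde z=\tau^{-6}dz,\qquad1-\tilde t\mp|\tilde x|=\frac1{t\pm|x|}.
\end{equation}
Let $\Omega=\iota^{-1}\{\tilde t>0\}$. This set contains the future of each of its points. If $t-|x|\geq1$ and $\tilde t<\frac13$, then $|x|<t/2$ and hence $t<2$. Therefore
\begin{equation}\label{known}
u\in L^6\cap L^{3k}\qquad\text{on }\ \{t>0\}\setminus\iota^{-1}\{\tilde t\geq\tfrac13\}.
\end{equation}
In view of \eqref{minbound}, it remains to prove
\begin{equation}\label{goal}
\int_\Omega u^{p+1}<\infty.
\end{equation}

\medskip
\emph{The transformed equation.} By \eqref{known}, $F_0=u^p1_{\{t>0\}\setminus\Omega}$ lies in $L^{6/5}$. The advanced solution with source $F_0$ vanishes on $\Omega$. So on $\Omega$, the retarded solution $\Box^{-1}F_0$ agrees with a free wave, whose data lie in $\HH^{1/2}$ by \eqref{str}. Thus
\[
u=w-\Box^{-1}(1_\Omega u^p)\qquad\text{on }\Omega,
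\]
where $w$ is a free wave with data in $\HH^{1/2}$. Define $U(\iota z)=\tau u(z)$ and $\tilde w(\iota z)=\tau w(z)$. By \eqref{inv} and the formula for $\Box^{-1}$,
\begin{equation}\label{kelvin}
U=\tilde w-\Box^{-1}(1_{\iota\Omega}\,aU^p)\quad\text{on }\iota\Omega,\qquad a=((1-\tilde t)^2-|\tilde x|^2)^{k-2}.
\end{equation}

The function $\tilde w$ is the restriction of a free wave with data $\tilde f\in\HH^{1/2}$. This is the classical conformal invariance of $\HH^{1/2}$, and we include a proof. For real $F\in C_0^\infty(\R^3)$, the functional $f\mapsto\int F\,S(t)f$ on $\HH^{1/2}$ has squared norm
\[
\mathcal N(F)=\iint\Big\langle\frac{\cos((t-t')|\nabla|)}{|\nabla|}F(t),F(t')\Big\rangle dt\,dt'=\frac1{2\pi}\iint_{m(z-z')>0}\frac{F(z)F(z')}{m(z-z')^{1/2}}dz\,dz'.
\]
Suppose $F$ is supported in the cone, and let $\tilde F(\iota z)=\tau^5F(z)$. By \eqref{inv}, $\mathcal N(\tilde F)=\mathcal N(F)$ and $\int\tilde w\tilde F=\int wF$. Hence $|\int\tilde w\tilde F|\lesssim_w\mathcal N(\tilde F)^{1/2}$, and the Riesz representation theorem provides $\tilde f$.

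\medskip
\emph{The flux estimate.} In the notation of section three,
\begin{equation}\label{dictionary}
V^{3/2}d\tilde z=|u|^{3k}dz,\qquad g\,d\tilde z=u^{p+1}dz,\qquad|aU^p|^{6/5}d\tilde z=|u^p|^{6/5}dz,\qquad\omega=|u|^{k-2}.
\end{equation}
For $T<1$, the preimage of $\D=\{0<\tilde t<T-|\tilde x|\}$ is bounded, by \eqref{inv}. So the restriction of $U$ to $\D$ extends to a solution of \eqref{Ueq} in case (B). We verify the hypotheses of Theorem \ref{flux} with $L=q$ and $c=c_0$, uniformly in $T$.

By \eqref{minbound} and dominated convergence, we can fix $\eps\leq c^4$ so that
\[
\int|u|^{3k}\min(1,\eps^{1/2}|u|^{k-2})^q\leq c.
\]
This gives \eqref{H2}. Next replace $U$ and $a$ by $\lambda^{1/2}U(\lambda\tilde z)$ and $\lambda^{2-k}a(\lambda\tilde z)$. This preserves case (B), now with $T_*=1/\lambda$, and it preserves all the quantities in \eqref{dictionary}. As $\lambda\to0$, the norm $\|\cdot\|_*$ of the rescaled data tends to zero, because $\tilde f\in\HH^{1/2}$. The other two terms in \eqref{H1} are integrals over the original layer $0<\tilde t<4\lambda$, and they tend to zero by \eqref{known}. Fix $\lambda$ so that \eqref{H1} holds.

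Theorem \ref{flux} gives $[g]_1\lesssim\eps$. The rescaled domain lies in a time interval of length $1/\lambda$, so $\int g\lesssim(1+1/\lambda)\eps$. Letting $T\to1$ proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
The set of data with $u\in L^{3k}(\R\times\R^2)$ is open by Theorem \ref{local}. By Theorem \ref{main}, it contains the dense subspace $\HH^{s_c}\cap\HH^{1/2}$.
\end{proof}

\end{document}
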